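\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Kl}{\mathbb K}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Ll}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\Mf}{\mathfrak M}
\newcommand{\N}{\mathfrak N}
\newcommand{\Bf}{\mathfrak B}
\newcommand{\s}{\mathfrak s}
\newcommand{\ot}{\otimes}
\newcommand{\sm}{\setminus}
\newcommand{\ep}{\epsilon}
\newcommand{\Jac}{\operatorname{Jac}_X}
\newcommand{\Higgs}{\operatorname{Higgs}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{Klein Kernels Determine Vector Bundles}
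\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every non--hyperelliptic curve $X$, and in every rank
$n$, a general vector bundle of Euler characteristic zero is determined
by the determinant of its Szeg\"o kernel, a scalar kernel function on
$X\times X$. Thus the Klein map of Ben-Zvi and Biswas is birational
onto its image, both on the full moduli space and for a general fixed
determinant. In genus $g$ this replaces the $n^g$ nonabelian theta
functions by at most $n^2g^2$ canonical coordinates. For a general
determinant, the values of the kernel at $(n^2-1)(g-1)+1$ general
points already generate the function field of the moduli space.

The proof recovers the action of the Jacobian on the moduli space from
the derivative of the Klein map, by means of a spanning theorem for
Higgs fields of rank one.
\end{abstract}

\maketitle

\section{Introduction.}

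Let $X$ be a smooth connected complex projective curve of genus $g$,
and let $\Mf_X(n)$ be the moduli space of semistable bundles of rank
$n\geq2$ and degree $n(g-1)$ on $X$. For a line bundle $\Lambda$ of this
degree, let $\N_X(n,\Lambda)\subset\Mf_X(n)$ be the locus of bundles
with determinant $\Lambda$. The bundles with a nonzero section form the
theta divisor $\Theta$. Pulling it back along the action of the
Jacobian, one attaches to a general bundle $E$ the divisor
$$
D_E=\{\Ll\in\Jac \;\vert\; h^0(E\ot\Ll)>0\}.
$$
On $\N_X(n,\Lambda)$, the {\em theta map} $E\mapsto D_E$ is the map
given by all $n^g$ nonabelian theta functions of level one
(\cite{BNR}).

The dimension of $\N_X(n,\Lambda)$ is only $(n^2-1)(g-1)$, and Ben-Zvi
and Biswas \cite{BB2} asked for a much smaller set of natural
coordinates. Their candidate is the {\em Klein kernel}
$\Kl(E)=\det\s_E$, where $\s_E$ is Fay's Szeg\"o kernel of a bundle
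$E\notin\Theta$ (\cite{Fay,BB1}). It records the restriction of $D_E$
to the surface $X-X\subset\Jac$, and for fixed $\Lambda$ it lies in a
vector space of dimension at most $n^2g^2$. Its jets along the diagonal
are opers. For $\Lambda=\Omega_X^{n/2}$ they conjectured that the {\em
Klein map} $E\mapsto\Kl(E)$ is finite onto its image, and they proved
this for its restriction to direct sums of line bundles.

In this paper we determine the general fiber of the Klein map on
$\Mf_X(n)$. Our main result, Theorem~\ref{main}, is the following.

\medskip
{\em For every non--hyperelliptic curve and every rank, a general
bundle $E\in\Mf_X(n)$ is determined by its Klein kernel. The Klein map
is birational onto its image on $\Mf_X(n)$, and on $\N_X(n,\Lambda)$
for general $\Lambda$.}
\medskip

\noindent Geometrically, $E$ is determined by the curve
$$
S_E=\{(x,y)\in X\times X\;\vert\; h^0(E(y-x))>0\},
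$$
a higher rank analogue of the Scorza correspondence of a theta
characteristic (see \cite{FI}). It follows that $E$ is determined by a
scalar oper of order $ng$. It also follows that the values of the
kernel at $(n^2-1)(g-1)+1$ general points map $\N_X(n,\Lambda)$
birationally onto a hypersurface in affine space.

Earlier results of this kind concern the full theta map. On a
non--hyperelliptic curve it is an embedding in rank two
(\cite{NR,BV1,vGI}), and Beauville suggested that it is generically
injective in every rank (\cite[6.1]{Be1}). Brivio and Verra \cite{BV2}
proved this for general $X$ and $g\gg n$, using the pullback of $D_E$
to $X^m$ with $m\geq3$. Hitching and Hoff \cite{HH} proved it for Petri
general curves of genus $g\geq(2n+2)(2n+1)$, using tangent cones at
singular points of $D_E$. The Klein map is a linear projection of the
theta map, so our theorem includes Beauville's statement for all
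non--hyperelliptic curves.

The main difficulty is to pass from the curve $S_E$ to the divisor
$D_E$. As in variational Torelli theorems (\cite{Do}), we use the
derivative of the map. Moving $x$ or $y$ has the same effect on
$E(y-x)$ as tensoring $E$ by a line bundle. This gives linear equations
for the vector fields by which $\Jac$ acts on $\Mf_X(n)$, and their
coefficients depend only on $S_E$ and its first order variation. We
prove that these equations have a unique solution
(Theorem~\ref{spanning}). Hence a local symmetry exchanging two sheets
of the Klein map commutes with the Jacobian, and so it preserves $D_E$.
A computation of the class group of $D_E$ then recovers $E$.

The hypotheses on $X$ and $\Lambda$ cannot be dropped. In genus three
and rank two, for example, the Klein map has degree three on
$\N_X(2,\Omega_X)$. We do not determine the exceptional determinants,
and in particular we do not compute the degree for
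$\Lambda=\Omega_X^{n/2}$ in general. Nor does our theorem assert
finiteness, which the base points of the theta series rule out in large
rank. These points are explained in \S\ref{limits}.

In \S\ref{kernels} we recall the Klein kernel and compute its
derivative. In \S\ref{higgs} we prove the uniqueness statement above,
in the form of a spanning theorem for Higgs fields of rank one. In
\S\ref{thetas}, which is independent of \S\ref{higgs}, we recover a
bundle from $D_E$. The main theorem and its consequences are proved in
\S\ref{klein}.

\section{Szeg\"o kernels and theta divisors.}\label{kernels}

\subsection{Notations.}
From now on $X$ is not hyperelliptic, so that $g\geq3$. We write
$\Omega=\Omega_X$ and $W=H^0(X,\Omega)$, and identify $H^1(X,\Oo)$ with
$W^*$. Evaluation at $p\in X$ gives an element $\ev_p\in W^*$, defined
up to a scalar. The diagonal of $X\times X$ is $\Delta$, and
$\delta:X\times X\to\Jac$ is the map $(x,y)\mapsto\Oo(y-x)$. For a
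vector bundle $E$ we put
$$
E^\vee=E^*\ot\Omega,\qquad \Higgs(E)=H^0(X,\End E\ot\Omega).
$$
We call $E$ {\em acyclic} if $h^0(E)=h^1(E)=0$. Acyclic bundles are
semistable.

Let $\Bf$ be the stack of bundles of rank $n$ and Euler characteristic
zero. It is smooth and irreducible of dimension $N=n^2(g-1)$, and its
general point is stable and acyclic. At a stable bundle $E$ the
cotangent space of $\Mf_X(n)$ is $\Higgs(E)$, of dimension $N+1$. The
transpose of the infinitesimal action of $\Jac$ is the trace
$\tr:\Higgs(E)\to W$.

The divisor $D_E$ is the scheme--theoretic pullback of $\Theta$, and
$S_E=\delta^*D_E$. If $D_E\neq\Jac$, its class is $n\vartheta$, where
$\vartheta$ is the principal polarization. If $S_E\neq X\times X$, it
is therefore a curve of degree $ng$ on the fibers of both projections.
``Very general'' means outside a countable union of proper closed
subsets.

\subsection{Local equations.}\label{local}
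We use the standard local description of cohomology in families. Let
$E_s$ be a family of bundles of Euler characteristic zero over a smooth
germ. There is a square matrix of holomorphic functions
$$
\mathsf M(s):H^0(E_0)\longrightarrow H^1(E_0)=H^0(E_0^\vee)^*,
\qquad \mathsf M(0)=0,
$$
which computes the cohomology of the $E_s$ compatibly with base change.
Its transpose computes the cohomology of the $E_s^\vee$, and
$\det\mathsf M$ is a local equation for the pullback of $\Theta$. The
derivative of $\mathsf M$ in a direction with Kodaira--Spencer class
$\kappa\in H^1(\End E_0)$ is the bilinear form
\begin{equation}\label{cup}
(u,v)\longmapsto\langle\kappa,u\ot v\rangle,\qquad
u\in H^0(E_0),\quad v\in H^0(E_0^\vee).
\end{equation}

\subsubsection{Definition.}
A point $z=(x,y)\in X\times X$ is a {\em simple point} of $E$ if
$h^0(E(y-x))=1$. We then choose generators
$$
u_z\in H^0(E(y-x)),\qquad v_z\in H^0(E^\vee(x-y)),
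$$
regarded as meromorphic sections of $E$ and $E^\vee$. Their product
$\phi_z=u_z\ot v_z\in\Higgs(E)$ is a Higgs field of rank one, defined up
to a scalar.

\subsubsection{Lemma.}\label{conormal}
{\em Let $\mathcal S\subset\Mf_X(n)\times X\times X$ be the pullback of
$\Theta$ by $(E,x,y)\mapsto E(y-x)$. Let $(E,z)\in\mathcal S$, with $E$
stable. Then $\mathcal S$ is smooth at $(E,z)$ if and only if $z=(x,y)$
is a simple point of $E$. In that case its conormal line is spanned by}
$$
\bigl(\phi_z,\,-(\tr\phi_z)(x),\,(\tr\phi_z)(y)\bigr)\in
\Higgs(E)\oplus\Omega_x\oplus\Omega_y.
$$

\subsubsection{Proof.}
If $z$ is not simple, $\det\mathsf M$ vanishes to order at least two.
Otherwise $\mathsf M$ is a single function, with differential given by
\eqref{cup}. The Kodaira--Spencer classes of the motions of $x$ and $y$
are the scalar classes $-\ev_x$ and $\ev_y$.

\subsection{The Klein kernel.}\label{klein kernel}
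Let $E$ be acyclic, with determinant $\Lambda$. Its Szeg\"o kernel
$\s_E$ is the unique section of $E\boxtimes E^\vee(\Delta)$ which
restricts to the identity on $\Delta$ (\cite{Fay,BB1}). The Klein kernel
is
$$
\Kl(E)=\det\s_E\in H^0(X\times X,\M_\Lambda),\qquad
\M_\Lambda=\Lambda\boxtimes(\Lambda^{-1}\ot\Omega^n)(n\Delta).
$$
It equals $1$ on $\Delta$. The value of $\s_E$ at $(x,y)$ is the
evaluation map $H^0(E(y))\to E(y)|_x$, and this map computes the
cohomology of $E(y-x)$. Hence the divisor of $\Kl(E)$ is $S_E$, as in
\cite{BB1}.

Conversely, $S_E$ determines $\Lambda$, since it cuts a member of
$|\Lambda(ny)|$ on $X\times\{y\}$. It then determines $\Kl(E)$ by the
normalization on $\Delta$. We may therefore let $\Lambda$ vary, and
regard the Klein map as the morphism
$$
\Kl:\Mf_X(n)\sm\Theta\longrightarrow\operatorname{Hilb}(X\times X),
\qquad E\longmapsto S_E.
$$

The line bundle $\M_\Lambda$ has degree $ng$ on the fibers of both
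projections. So a section which vanishes on $ng+1$ fibers of one
projection, or on $(ng+1)\Delta$, is zero. In particular
$$
h^0(\M_\Lambda)\leq(ng+1)(ng-g+1)\leq n^2g^2.
$$

\section{Higgs fields of rank one.}\label{higgs}

\subsection{The spanning theorem.}
In this section we allow $n=1$.

\subsubsection{Theorem.}\label{spanning}
{\em Let $E\in\Mf_X(n)$ be general, and let $t:\Higgs(E)\to W$ be a
linear map. Suppose that for every simple point $z=(x,y)$ of $E$, the
form $t(\phi_z)$ vanishes at $x$ and at $y$. Then $t=0$.}

\subsubsection{}\label{open}
We call $\phi_z\ot\ev_x$ and $\phi_z\ot\ev_y$ the {\em test vectors} of
$E$. The theorem says that they span $\Higgs(E)\ot W^*$. The simple
points form an open subset of $S_E$, so by continuity the span does not
change if finitely many of them are discarded.

Let $E_s$ be a family with $E_0$ semistable and $S_{E_0}\neq X\times
X$. Fix $p\in X$. For small $s$ the spaces $\Higgs(E_s)$ lie in the
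vector bundle with fibers $H^0(\End E_s\ot\Omega(p))$, so we may speak
of limits of test vectors. Each point of the curve $S_{E_0}$ is
approximated by points of all the nearby curves $S_{E_s}$. Hence each
test vector of $E_0$ is a limit of test vectors of $E_s$ as $s\to0$.

Among stable bundles with $S_E\neq X\times X$, the spanning property is
therefore open in the analytic topology. It is also constructible. So
it suffices to find one such bundle with the spanning property in each
rank. We do this by induction, deforming the direct sum of a general
bundle and a special line bundle. Direct sums of this shape also occur
in Beauville's study of the theta map in low genus (\cite{Be2}).

\subsection{A special line bundle.}
Let $\omega_0\in W$ be general. By the general position theorem
(\cite[III.1]{ACGH}), its divisor consists of $2g-2$ distinct points,
and a form vanishing at any $g-1$ of them is a multiple of $\omega_0$.
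Here we use that $X$ is not hyperelliptic. Split this divisor as $A+B$,
with $\deg A=\deg B=g-1$, and put $L=\Oo(A)$. Then $H^0(L)=\C a$ and
$H^0(L^\vee)=\C b$, where $ab=\omega_0$.

For $x\in A$, choose a form $\omega_x\notin\C\omega_0$ vanishing on
$A-x$. It vanishes at no point of $B+x$. Thus $\omega_0$ and the
$\omega_x$ form a basis of $W$, and the function
$f_x=\omega_x/\omega_0$ has polar divisor exactly $B+x$.

We have $h^0(L(y))=1$ for $y\notin B$, and $h^0(L(y))=2$ for $y\in B$.
It follows that
$$
S_L=\Delta+(A\times X)+(X\times B).
$$
The multiplicities are one because $S_L$ has degree $g$ on the fibers.
The points of $\Delta$ are simple, with $\phi_z=\omega_0$. The points
$z=(x,y)$ with $x\in A$ and $y\notin A+B$ are also simple, with
\begin{equation}\label{uvL}
u^L_z=a,\qquad v^L_z=b\,(f_x-f_x(y)),\qquad
\phi_z=\omega_x-f_x(y)\omega_0.
\end{equation}

\subsubsection{Lemma.}\label{rank one}
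{\em The test vectors of $L$ span $W\ot W^*$. In particular
Theorem~\ref{spanning} holds for $n=1$.}

\subsubsection{Proof.}
Let $t:W\to W$ annihilate the test vectors. The points of $\Delta$ show
that $t(\omega_0)=0$. By \eqref{uvL}, each $t(\omega_x)$ then vanishes
at a general point $y$, and so is zero.

\subsection{Intersection points.}\label{nodes}
Let $F$ be a general acyclic bundle of rank $r\geq1$, and fix $x\in A$.
Put $G=F^\vee(x)$ and $H=H^0(G)$, so that $\dim H=r$. The divisor cut by
$S_F$ on $\{x\}\times X$ is the degeneracy divisor of the evaluation
map $H\ot\Oo\to G$. We claim the following.
\begin{enumerate}
\item This divisor consists of $rg$ distinct points $z_i=(x,y_i)$, with
$y_i\notin A+B$. In particular the $z_i$ are simple points of $F$.
\item Any $r$ of the sections $v_i=v^F_{z_i}\in H$ are linearly
independent.
\end{enumerate}
These conditions are open, so one example suffices. Following Tyurin
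\cite{Ty}, let $G\supset\Oo^r$ be the elementary modification at $rg$
general points $y_i$ in general directions $v_i\in\C^r$. We need only
check that $G(-x)$ is acyclic. This is an open condition, and it holds
when each coordinate axis is used as a direction $g$ times, since
$G(-x)$ is then a sum of general line bundles of degree $g-1$.

Denote the set of the $z_i$ by $Z_x$. Our situation has a symmetry
which replaces $F,L$ by $F^\vee,L^\vee$, and exchanges $A$ with $B$,
$x$ with $y$, and $u_z$ with $v_z$. So for $y\in B$ we obtain a set
$Z^y=S_F\cap(X\times\{y\})$ with the analogous properties. Since $S_F$
misses $\Delta$, the set $Z=S_F\cap S_L$ is the union of the $Z_x$ and
the $Z^y$. The curves $S_F$ and $S_L$ cross transversally at each point
of $Z$.

Consider the decomposition
\begin{gather*}
\Higgs(F\oplus L)=\Higgs(F)\oplus W\oplus P\oplus Q,\\
P=H^0(L\ot F^\vee),\qquad Q=H^0(F\ot L^\vee).
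\end{gather*}
Since $F$ is acyclic, $P$ and $Q$ have dimension $r(g-1)$, and
$$
P=\bigoplus_{x\in A}P_x,\qquad P_x=a\cdot H^0(F^\vee(x)).
$$
Similarly $Q$ is the direct sum of the spaces $Q_y=b\cdot H^0(F(y))$,
for $y\in B$. Each $z\in Z$ gives nonzero vectors
$$
\alpha_z=u_z^L\ot v_z^F\in P,\qquad \beta_z=u_z^F\ot v_z^L\in Q.
$$
For $z=z_i\in Z_x$ we write $\alpha_i,\beta_i$. Note that
$\alpha_i=av_i\in P_x$. The next lemma says that the $\beta_i$ form the
Gale dual of the configuration of the $v_i$.

\subsubsection{Lemma.}\label{gale}
{\em The sections $u^F_{z_i}$ can be scaled so that $\sum c_i\beta_i=0$
if and only if there is a $\lambda\in H^*$ with $c_i=\lambda(v_i)$ for
all $i$.}

\subsubsection{Proof.}
Dualize the evaluation map and tensor by $\Omega$. This gives an exact
sequence
$$
0\longrightarrow F(-x)\longrightarrow H^*\ot\Omega
\xrightarrow{\ (e_i)\ }\bigoplus_i\C_{y_i}\longrightarrow0,\qquad
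e_i(\eta)=\frac{\langle\eta,v_i\rangle}{\omega_0}(y_i).
$$
Since $H^0(F(-x))=0$, the $rg$ functionals $e_i$ form a basis of the
dual of $H^*\ot W$. Let $u_i$ be the dual basis of $H^*\ot W$. Then
$u_i$ is a section of $F(y_i-x)$, and we take $u^F_{z_i}=u_i$.

Write $f=f_x$ and $\eta=\sum c_iu_i$. By \eqref{uvL}, the relation
$\sum c_i\beta_i=0$ means that
$$
f\eta=\sum c_if(y_i)u_i.
$$
This forces $f\eta$ to be holomorphic. Conversely, if $f\eta$ is
holomorphic then the equality holds, because each $e_i$ takes the same
value on both sides. Now $f\eta$ is holomorphic exactly when $\eta$
vanishes on $B+x$, that is, when $\eta=\lambda\ot\omega_0$ for some
$\lambda\in H^*$. In that case $c_i=e_i(\eta)=\lambda(v_i)$.

\subsubsection{}
Choose general elements
$$
\xi\in P^*=H^1(L^*\ot F),\qquad \zeta\in Q^*=H^1(F^*\ot L).
$$
Let $K\subset P\oplus Q$ be the hyperplane of pairs $(\alpha,\beta)$
with $\xi(\alpha)=\zeta(\beta)$. It contains the vectors
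$$
\gamma_z=\zeta(\beta_z)\,\alpha_z+\xi(\alpha_z)\,\beta_z,\qquad z\in Z.
$$

\subsubsection{Lemma.}\label{one fiber}
{\em For $x\in A$, the $\gamma_z$ with $z\in Z_x$ span
$K_x=K\cap(P_x\oplus Q)$. For $y\in B$, the $\gamma_z$ with $z\in Z^y$
span $K^y=K\cap(P\oplus Q_y)$.}

\subsubsection{Proof.}
By symmetry it suffices to prove the first statement. We have $rg$
vectors $\gamma_i$ in a space of dimension $rg-1$. By semicontinuity it
is enough to find one pair $(\xi,\zeta)$ for which the space of linear
relations among them has dimension at most one.

Choose $\xi$ so that all the numbers $p_i=\xi(\alpha_i)$ are nonzero.
By Lemma~\ref{gale}, the numbers $q_i=\zeta(\beta_i)$ can be prescribed
arbitrarily subject to $\sum q_iv_i=0$. Take for $(q_i)$ a nontrivial
relation among $v_1,\dots,v_{r+1}$, extended by zero. This relation is
unique up to a scalar, and $q_1,\dots,q_{r+1}$ are nonzero.

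Suppose that $\sum c_i\gamma_i=0$. The component in $P$ gives $\sum
c_iq_iv_i=0$, so $c_1,\dots,c_{r+1}$ have a common value $c$. The
component in $Q$ gives $c_ip_i=\lambda(v_i)$ for some $\lambda\in H^*$.
The functionals $\lambda$ and $v\mapsto c\,\xi(av)$ agree on
$v_1,\dots,v_{r+1}$, so they are equal. Hence $c_i=c$ for all $i$.

\subsubsection{Lemma.}\label{all fibers}
{\em The vectors $\gamma_z\ot\ev_x$ and $\gamma_z\ot\ev_y$, for
$z=(x,y)\in Z$, span $K\ot W^*$.}

\subsubsection{Proof.}
Let $t:K\to W$ annihilate them. By Lemma~\ref{one fiber}, the forms in
$t(K_x)$ vanish at $x$ for $x\in A$, and those in $t(K^y)$ vanish at $y$
for $y\in B$.

The subspace $\ker\xi\subset P$ lies in every $K^y$. So the forms in
$t(\ker\xi)$ vanish on $B$, and are multiples of $\omega_0$. For each
$x\in A$ we have $K=\ker\xi+K_x$. Hence all forms in $t(K)$ vanish on
$A$, and $t(K)\subset\C\omega_0$.

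Now let $z=(x,y_i)\in Z_x$. The form $t(\gamma_z)$ vanishes at $y_i$,
and $\omega_0$ does not. So $t(\gamma_z)=0$, and $t$ vanishes on every
$K_x$. These subspaces span $K$, because the $P_x$ span $P$.

\subsection{Proof of Theorem~\ref{spanning}.}
Let $n=r+1\geq2$, and suppose that the theorem holds for the bundle $F$
of \S\ref{nodes}. In a versal deformation of $E_0=F\oplus L$, choose an
arc $E_\ep$ with Kodaira--Spencer class $\xi+\zeta$. The stable acyclic
bundles are the complement of a proper analytic subset. So we may
choose the second order term of the arc so that $E_\ep$ is stable and
acyclic for small $\ep\neq0$.

Let $R\subset\Higgs(E_0)\ot W^*$ be spanned by the limits, as
$\ep\to0$, of test vectors of $E_\ep$. The simple points of $F$ and of
$L$ outside $Z$ are simple points of $E_0$. By \S\ref{open}, the
induction hypothesis and Lemma~\ref{rank one},
\begin{equation}\label{diagonal}
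(\Higgs(F)\oplus W)\ot W^*\subset R.
\end{equation}

Now let $z=(x,y)\in Z$, and put $p=\xi(\alpha_z)$ and
$q=\zeta(\beta_z)$. Both are nonzero. Apply \S\ref{local} to the family
$E_\ep(y'-x')$, with $(x',y')$ near $z$, using the bases $u^F_z,u^L_z$
and $v^F_z,v^L_z$. By \eqref{cup} the matrix is
$$
\mathsf M=\begin{pmatrix}s_1&\ep p\\ \ep q&s_2\end{pmatrix}
+(\text{terms of order at least two in }s_1,s_2,\ep).
$$
Here $s_1,s_2$ are local equations of $S_F,S_L$. By transversality they
are coordinates on $X\times X$ at $z$.

Substitute $s_1=\ep p$ and $s_2=\ep\sigma$. Then
$\ep^{-2}\det\mathsf M=p(\sigma-q)+O(\ep)$. By the implicit function
theorem, $\det\mathsf M$ vanishes along an arc with $\sigma=q+O(\ep)$.
Along this arc
$$
\ep^{-1}\mathsf M\longrightarrow
\begin{pmatrix}p&p\\ q&q\end{pmatrix},
$$
which has rank one. So the arc consists of simple points of $E_\ep$ for
small $\ep\neq0$. Their Higgs fields, suitably scaled, converge to
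$$
(u^F_z-u^L_z)\ot(q\,v^F_z-p\,v^L_z)
=q\,u^F_z\ot v^F_z+p\,u^L_z\ot v^L_z-\gamma_z.
$$
By \eqref{diagonal} it follows that $R$ contains $\gamma_z\ot\ev_x$ and
$\gamma_z\ot\ev_y$. By Lemma~\ref{all fibers}, $R$ contains $K\ot W^*$.
Therefore
$$
\dim R\geq g\bigl(r^2(g-1)+1+g+2r(g-1)-1\bigr)=g(N+1).
$$
Thus for small $\ep\neq0$ the bundle $E_\ep$ has $g(N+1)$ linearly
independent test vectors. As $E_\ep$ is stable, they span
$\Higgs(E_\ep)\ot W^*$. This completes the induction.

\section{The theta divisor of a general bundle.}\label{thetas}

In this section $n\geq2$. We recover $E$ from the class group of $D_E$.
The method is modeled on the use of Picard groups for determinantal
varieties in projective space (see \cite{Lo,FF}). The positivity that it
requires comes from Fulton and Lazarsfeld \cite{FL}.

\subsection{A small resolution.}
Let $\Pc$ be the Poincar\'e bundle on $X\times\Jac$, normalized to be
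trivial over a point of $X$, and let $\pi$ be the projection to $\Jac$.
For a bundle $G$ of rank $n$, put $d=g-1+\chi(G)$ and
$$
Y(G)=\{(\Ll,[u])\;\vert\;\Ll\in\Jac,\ [u]\in\Pp H^0(G\ot\Ll)\}.
$$
Choose a reduced divisor $C$ of large degree on $X$. Let $\Pp(\V)$ be
the bundle of lines in $\V=\pi_*(G(C)\ot\Pc)$. Then $Y(G)$ is the
subscheme of $\Pp(\V)$ on which the $k=n\deg C$ polar coefficients of
$u$ vanish. Each of these is a section of a line bundle numerically
equivalent to $\Oo(1)$. We have $\dim\Pp(\V)=d+k$.

\subsubsection{Lemma.}\label{lefschetz}
{\em The restriction $H^i(\Pp(\V),\Z)\to H^i(Y(G),\Z)$ is bijective for
$i<d$, and injective with torsion free cokernel for $i=d$. For general
$G$ with $d\geq1$, the scheme $Y(G)$ is smooth and connected of
dimension $d$.}

\subsubsection{Proof.}
The bundle $G(C)$ is an iterated extension of line bundles of degree at
least $2g-1$. The direct images attached to these line bundles have
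ample duals (\cite{FL}, \cite[VII.2]{ACGH}). So $\V^*$ is ample, that
is, $\Oo(1)$ is ample. The complement of $Y(G)$ is therefore a union of
$k$ smooth affine varieties of dimension $d+k$, and has no cohomology in
degrees above $d+2k-1$. By duality $H_i(\Pp(\V),Y(G);\Z)=0$ for $i\leq
d$. This gives the first statement.

The scheme $Y(G)$ is smooth of dimension $d$ at $(\Ll,[u])$ if and only
if multiplication by $u$ maps $H^1(\Oo)$ onto $H^1(G\ot\Ll)$. Dually,
this fails exactly when
\begin{equation}\label{singular}
\langle v,u\rangle=0\ \text{ in $W$, for some nonzero }
v\in H^0(G^\vee\ot\Ll^{-1}).
\end{equation}
If $G$ moves in a versal family, the corresponding condition for the
total space is $u\ot v=0$, which never holds. The second statement now
follows from generic smoothness and the first.

\subsubsection{}\label{count}
We will use the following standard dimension count. Fix a bundle $F$,
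and let $G$ vary among bundles of given rank and degree. The injections
of sheaves $F\to G$ form an open substack of the stack of extensions of
coherent sheaves by $F$. The latter is a vector bundle stack over the
smooth irreducible stack of sheaves with the rank and degree of $G/F$.
So the stack of injections, if nonempty, is irreducible of dimension
$$
-\chi(G/F,G)=-\chi(G,G)+\chi(F^*\ot G).
$$
For $G\in\Bf$ this number is $N-n\deg F$.

\subsubsection{Lemma.}\label{small}
{\em For general $E\in\Bf$, the locus where $h^0(E\ot\Ll)\geq2$ has
dimension at most $g-4$ in $D_E$, and its preimage in $Y(E)$ has
dimension at most $g-3$. The divisor $D_E$ is integral and normal, and
its class group is $\Pic Y(E)$.}

\subsubsection{Proof.}
Consider pairs $(E,V)$ with $V\subset H^0(E)$ of dimension two. Those
for which $V\ot\Oo\to E$ is injective form a stack of dimension $N-4$,
by \S\ref{count}. Otherwise $V$ generates a line bundle $F\subset E$ of
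some degree $e>0$. The pair $(F,V)$ is then a map $X\to\Pp^1$ modulo
$\mathrm{PGL}_2$, and depends on at most $h^0(F^2)-3\leq2e-3$
parameters. So these pairs $(E,V)$ form a stack of dimension at most
$$
(2e-3)+(N-ne-1)\leq N-4.
$$
For general $E$, it follows that the pairs $(\Ll,V)$ with $V\subset
H^0(E\ot\Ll)$ form a set of dimension at most $g-4$. This gives both
bounds.

The projection $Y(E)\to D_E$ is an isomorphism where $h^0(E\ot\Ll)=1$.
So $D_E$ is an irreducible hypersurface which is smooth in codimension
one, hence normal. The projection is an isomorphism outside subsets of
codimension at least two on both sides, so it identifies the class
groups.

\subsubsection{Proposition.}\label{picard}
{\em Suppose that $(g,n)\neq(3,2)$. For very general $E\in\Bf$,}
$$
\Pic Y(E)=\Pic(\Jac)\oplus\Z\cdot\Oo(1).
$$

For $g\geq4$ this follows from Lemma~\ref{lefschetz}, since restriction
from $\Pp(\V)$ is an isomorphism of Hodge structures on $H^1$ and
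$H^2$. For $g=3$ we adapt Lefschetz's proof of the Noether--Lefschetz
theorem.

\subsection{Genus three.}
Let $g=3$ and $n\geq3$. Call a singular point $(\Ll,[u])$ of $Y(E)$ a
{\em good node} if $h^0(E\ot\Ll)=1$ and $D_E$ has an ordinary double
point at $\Ll$.

\subsubsection{Lemma.}\label{nodal}
{\em For $E$ outside a closed substack of codimension at least two in
$\Bf$, the scheme $Y(E)$ is a surface which is smooth except for at
most one good node.}

\subsubsection{Proof.}
We examine the solutions $(E,\Ll,[u],[v])$ of \eqref{singular}.

Suppose first that $u$ vanishes at a point $p$. Then $F=\Ll^{-1}(p)$ is
a subsheaf of $E$ of rank and degree one. By \S\ref{count}, such pairs
$F\subset E$ form an irreducible stack of dimension $N+2-n$. This
suffices if $n\geq4$. If $n=3$, we note that $v$ gives a nonzero map
$E/F\to F\ot\Omega(-p)$. For a general pair, $G=(E/F)^\vee\ot F$ is a
general bundle of rank two with $\chi(G)=1$. Among rank two bundles
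with $\chi=-1$, those with a section have codimension at least two,
again by \S\ref{count}. So $H^0(G(-p))=0$ for all $p$. The existence of
$v$ is thus a proper closed condition on the pair, and we again obtain
dimension at most $N-2$. The case where $v$ has a zero follows by
replacing $E$ with $E^\vee$.

If $u$ and $v$ have no zeros, they define a flag of subbundles
$\Ll^{-1}\subset\ker v\subset E$. Its successive quotients are
$\Ll^{-1}$, a bundle of rank $n-2$, and $\Ll^{-1}\ot\Omega$. Being
iterated extensions, these solutions form an irreducible stack
$\mathfrak C$.

We exhibit a good node in $\mathfrak C$. Choose $e\in
H^1(\Omega^{-1})=H^0(\Omega^2)^*$ so that the induced symmetric map
$e:W\to W^*$ is invertible. A sum of evaluations at three general
points will do. Let $E$ be the direct sum of an acyclic bundle of rank
$n-2$ and the extension of $\Omega$ by $\Oo$ with class $e$. Then
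$h^0(E)=1$, and the two maps in the extension give a point of
$\mathfrak C$ with $\Ll=\Oo$. For small $\lambda\in W^*$, the cohomology
of $E\ot\exp(\lambda)$ is computed by a map $\C\oplus W\to W^*\oplus\C$
of the form
$$
\begin{pmatrix}\lambda+O(\lambda^2)&e+O(\lambda)\\
0&\lambda^t+O(\lambda^2)\end{pmatrix}.
$$
The leading term of its determinant is a nonzero multiple of the
nondegenerate form $\lambda^te^{-1}\lambda$. So this point is a good
node.

Good nodes form an open substack of $\mathfrak C$. Near one of them,
the local equation of $D_E$ has a unique critical point. The
differential of the critical value, as a function of $E$, is $u\ot v$.
So $\mathfrak C$ is locally a smooth hypersurface of $\Bf$, with
conormal vector $u\ot v$. Hence $\dim\mathfrak C=N-1$, and the points
of $\mathfrak C$ which are not good nodes have dimension at most $N-2$.

Finally, $u\ot v$ determines the subbundle $\Ll^{-1}\subset E$. Two
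distinct good nodes in $\mathfrak C$ over the same $E$ therefore give
transverse hypersurfaces. So the bundles with two such nodes also have
codimension two.

\subsubsection{Proof of Proposition~\ref{picard} for $g=3$.}
In a smooth projective family the Picard number is minimal at very
general points. By Lemma~\ref{lefschetz}, it therefore suffices to find
one smooth surface $Y(E)$ on which all divisor classes lie in the
rational span of $H^2(\Jac)$ and $c_1(\Oo(1))$.

Fix $p\in X$, and choose a general pair of rank $n$ bundles $E^-\subset
E^+$ with $\chi(E^\pm)=\pm1$ and $E^+/E^-\cong\C_p^2$. The intermediate
bundles $E_s$ are parametrized by $s\in\Pp^1$. The stack of triples
$E^-\subset E\subset E^+$ is a $\Pp^1$--bundle over the stack of pairs,
and a bundle of partial flag varieties over $\Bf$. So no $E_s$ lies in
the exceptional locus of Lemma~\ref{nodal}. Moreover, for general $s$
we have $Y(E_s)=D_{E_s}$ by Lemma~\ref{small}, and this surface is
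smooth.

The bundles $E^\pm$ are general, so $Y(E^+)$ is a smooth threefold and
$Y(E^-)$ is a smooth connected curve. The surfaces $Y(E_s)$ form a
pencil in $Y(E^+)$ with base scheme $Y(E^-)$. By Lemma~\ref{nodal} it is
a Lefschetz pencil.

Let $s$ be very general, and let $\gamma$ be a divisor class on
$Y(E_s)$. Then $\gamma$ remains of type $(1,1)$ under parallel transport
along every path. Suppose that $\gamma$ is not invariant under
monodromy. By the Picard--Lefschetz formula, the vanishing cycle of some
nodal fiber $Y(E_{s_0})$ is then of type $(1,1)$ on all nearby smooth
fibers.

We show that this is impossible. The line bundle $\Oo(D_{E_s})$ on
$\Jac$ is independent of $s$. It is globally generated, since its class
is $n\vartheta$. Let $\theta_s$ be sections defining the $D_{E_s}$, and
let $h$ be a section which does not vanish at the node. In linear
coordinates $\lambda_i$ on $\Jac$, the residue of
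$h\,d\lambda_1\,d\lambda_2\,d\lambda_3/\theta_s$ is a holomorphic
two--form on $D_{E_s}$. In Morse coordinates the family is
$w_1^2+w_2^2+w_3^2=s-s_0$. So the period of this form over the
vanishing cycle is asymptotic to a nonzero multiple of $\sqrt{s-s_0}$,
and the vanishing cycle is not of type $(1,1)$.

Thus $\gamma$ is invariant. By the global invariant cycle theorem
(\cite[4.1.1]{De}), it is the restriction of a rational class on the
blowup of $Y(E^+)$ along $Y(E^-)$. By Lemma~\ref{lefschetz},
$H^2(Y(E^+))$ is spanned by $H^2(\Jac)$ and $c_1(\Oo(1))$. The
exceptional divisor is irreducible, and it cuts the class $c_1(\Oo(1))$
on $Y(E_s)$. This proves the proposition.

\subsection{Recovering the bundle.}

\subsubsection{Proposition.}\label{theta torelli}
{\em There is a countable union of proper closed subsets of $\Mf_X(n)$
such that any two bundles $E,E'$ outside it with $D_E=D_{E'}$ are
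isomorphic.}

\subsubsection{Proof.}
By \S\ref{klein kernel}, $E$ and $E'$ have the same determinant. For
$(g,n)=(3,2)$ the theta map is an embedding (\cite{NR}), and we are
done. Otherwise we may assume that Lemma~\ref{small} and
Proposition~\ref{picard} apply to both bundles. Put $D=D_E=D_{E'}$, and
$$
\Fc_E=R^1\pi_*(E\ot\Pc),\qquad \Gc_E=R^1\pi_*(E^\vee\ot\Pc^{-1}).
$$
The sheaf $\Fc_E$ is the cokernel of a map between vector bundles of
equal rank on $\Jac$, whose determinant defines $D$. The sheaf $\Gc_E$ is
the cokernel of the transpose. So both are Cohen--Macaulay, hence
reflexive, sheaves of rank one on $D$.

Where $h^0(E\ot\Ll)=1$ we have $\Gc_E=\Oo(1)$ and
$\Fc_E\ot\Gc_E=\Oo_D(D)$. Hence the quotient of the class group of $D$
by $\Pic(\Jac)$ is infinite cyclic, and its two generators are $\Fc_E$
and $\Gc_E$. The same holds for $E'$. So for some line bundle
$\mathcal T$ on $\Jac$,
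$$
\Fc_{E'}\cong\Fc_E\ot\mathcal T\qquad\text{or}\qquad
\Fc_{E'}\cong\Gc_E\ot\mathcal T.
$$
By Grothendieck--Riemann--Roch, each of $\Fc_E,\Gc_E,\Fc_{E'}$ has Chern
character $n\vartheta$ in $H^*(\Jac,\Q)$. Thus $\vartheta\cdot
c_1(\mathcal T)=0$. Since $g\geq3$, the hard Lefschetz theorem gives
$c_1(\mathcal T)=0$.

Let $j:X\to\Pic^0(\Jac)$ be the Abel--Jacobi embedding defined by $\Pc$.
Up to a shift, $\Fc_E$ and $\Gc_E$ are the Fourier--Mukai transforms of
$j_*E$ and $(-j)_*E^\vee$. This transform is an equivalence, and it
exchanges translations with twists by line bundles in $\Pic^0$
(\cite{Mu}). So $j_*E'$ is a translate of $j_*E$ or of $(-j)_*E^\vee$.

In the second case there is an automorphism $\iota$ of $X$ such that
the divisors $p+\iota(p)$ are all linearly equivalent. This is
impossible, since $X$ is not hyperelliptic. In the first case the
translation induces an automorphism $\iota$ with $\iota(p)+q\sim
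p+\iota(q)$ for all $p,q$. As $X$ is not hyperelliptic these divisors
are equal, so $\iota$ is the identity. The translation is then trivial,
and $E'\cong E$.

\section{The Klein map.}\label{klein}

\subsection{Birationality.}

\subsubsection{Theorem.}\label{main}
{\em Let $X$ be any non--hyperelliptic curve, and let $n\geq2$.
\begin{enumerate}
\item The Klein map on $\Mf_X(n)\sm\Theta$ is birational onto its image.
\item For general $\Lambda$, the Klein map
$$
\Kl:\N_X(n,\Lambda)\sm\Theta\longrightarrow H^0(X\times X,\M_\Lambda)
$$
is birational onto its image.
\end{enumerate}}

\subsubsection{Proof of (1).}
Let $E$ be general. By Lemma~\ref{conormal}, a tangent vector killed by
$d\Kl$ is annihilated by all the $\phi_z$. These span $\Higgs(E)$, by
Theorem~\ref{spanning}. So $\Kl$ is generically finite onto its image.

Suppose that its degree is greater than one. Let $\mathfrak U$ be a
dense open set of stable acyclic bundles which satisfy
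Theorem~\ref{spanning} and Lemma~\ref{small}. Over a dense open subset
of its image, $\Kl$ is a finite \'etale cover contained in $\mathfrak U$.
Exchanging two sheets gives a biholomorphism $\psi:U\to U'$ between
disjoint nonempty analytic open subsets of $\mathfrak U$, with
$\Kl\circ\psi=\Kl$. Thus $\psi\times\mathrm{id}$ identifies the parts of
the divisor $\mathcal S$ over $U$ and over $U'$.

Let $E\in U$ and $E'=\psi(E)$, and let $\psi^*:\Higgs(E')\to\Higgs(E)$ be
the cotangent map. By Lemma~\ref{conormal}, each simple point $z=(x,y)$
of $E$ is a simple point of $E'$. Let $\phi'_z$ be its Higgs field for
$E'$. The conormal lines of $\mathcal S$ correspond, so after scaling
$\phi_z'$ we have
$$
\psi^*\phi_z'=\phi_z,\qquad (\tr\phi_z')(x)=(\tr\phi_z)(x),\qquad
(\tr\phi_z')(y)=(\tr\phi_z)(y).
$$
Therefore the linear map
$$
t=\tr-\tr\circ(\psi^*)^{-1}:\Higgs(E)\longrightarrow W
$$
satisfies the hypothesis of Theorem~\ref{spanning}, and $t=0$.

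This holds at every point of $U$. It says that $\psi$ preserves each
vector field of the action of $\Jac$. Integrating, we find for each
$E\in U$ a neighborhood $V$ of the origin in $\Jac$ such that
$$
\psi(E\ot\Ll)=E'\ot\Ll\qquad\text{for all }\Ll\in V.
$$
In particular $S_{E\ot\Ll}=S_{E'\ot\Ll}$ for $\Ll\in V$. So $D_E$ and
$D_{E'}$ have the same intersection with the open set $V+\delta(X\times
X)$. This intersection is nonempty, since $S_E$ is nonempty. Both
divisors are integral, so $D_E=D_{E'}$.

By Baire's theorem we can choose $E\in U$ so that
Proposition~\ref{theta torelli} applies to $E$ and $E'$. Then $E\cong
E'$, which contradicts the disjointness of $U$ and $U'$.

\subsubsection{Proof of (2).}
By (1), the Klein map is an embedding on a dense open subset of
$\Mf_X(n)$. For general $\Lambda$, this subset meets the irreducible
variety $\N_X(n,\Lambda)$.

\subsection{Coordinates.}
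In the terminology of \cite{BB2}, the restriction of $\Kl(E)$ to
$(k+1)\Delta$ is a shifted $\mathrm{GL}_k$--oper. It corresponds to a
monic scalar differential operator of order $k$ on $X$. For $k=n$ it is
the Wirtinger oper of $E$. For fixed $\Lambda$ and $z\in X\times X$, let
$\Kl_z$ be the regular function $E\mapsto\det\s_E(z)$ on
$\N_X(n,\Lambda)\sm\Theta$, computed in a chosen basis of the fiber of
$\M_\Lambda$ at $z$.

\subsubsection{Corollary.}
{\em Let $X$ be non--hyperelliptic, let $\Lambda$ be general, and put
$m=(n^2-1)(g-1)$.
\begin{enumerate}
\item A general $E\in\N_X(n,\Lambda)$ is determined by the oper
$\Kl(E)|_{(ng+1)\Delta}$.
\item For general points $z_1,\dots,z_{m+1}$ of $X\times X$, the
functions $\Kl_{z_1},\dots,\Kl_{z_m}$ are \'etale coordinates on a dense
open subset of $\N_X(n,\Lambda)$. Together with $\Kl_{z_{m+1}}$ they map
$\N_X(n,\Lambda)$ birationally onto a hypersurface in $\C^{m+1}$.
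\end{enumerate}}

\subsubsection{Proof.}
By \S\ref{klein kernel}, a section of $\M_\Lambda$ is determined by its
restriction to $(ng+1)\Delta$. This gives (1).

Evaluations at points span the dual of $H^0(\M_\Lambda)$. By
Theorem~\ref{main}, the differentials $d\Kl_z$ therefore span the
cotangent space of $\N_X(n,\Lambda)$ at a general point. So $m$ general
functions $\Kl_z$ define a generically finite map to $\C^m$. Its general
fiber consists of finitely many bundles with distinct Klein kernels. One
more general function $\Kl_z$ separates these bundles, which proves (2).

\subsection{Limits of the theorem.}\label{limits}

\subsubsection{Hyperelliptic curves.}
Let $X$ be hyperelliptic of genus $g\geq3$, with involution $\iota$. The
involution $E\mapsto\iota^*E^\vee$ of $\Mf_X(n)$ is nontrivial and
preserves $D_E$ (\cite[\S6]{Be1}), so it preserves $\Kl(E)$. Thus for
$g\geq3$ and $n\geq2$, the Klein map on $\Mf_X(n)$ is birational onto its
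image if and only if $X$ is not hyperelliptic.

\subsubsection{Special determinants.}
For $g=3$, the theta map identifies $\N_X(2,\Omega)$ with the Coble
quartic in $\Pp^7$, whose singular points are the decomposable bundles
(\cite{NR}). The integral surface $X-X$ is the theta divisor of a bundle
in $\N_X(2,\Omega)$ (\cite[2.5]{Be1}), so it is a smooth point of the
quartic. The Klein map is the projection from this point, and has degree
three. We do not know whether exceptional determinants exist for other
values of $(g,n)$.

\subsubsection{Finiteness.}
For all large $n$ there are semistable bundles $E_0$ with $D_{E_0}=\Jac$
(\cite{Ra}, \cite[2.3, 6.3]{Be1}). After a twist, $E_0$ has any given
determinant $\Lambda$. Choose an arc $E_s$ through $E_0$ in
$\N_X(n,\Lambda)$ which is acyclic for $s\neq0$, and let $D$ be the limit
of the divisors $D_{E_s}$. The theta group acts irreducibly on
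$H^0(\Oo(D))$, so $D$ does not contain all $n$--torsion points of
$\Jac$. Twisting the arc by one of them, we may assume that $0\notin D$.
Then $\Kl(E_s)$ converges, although $E_s$ tends to a point of $\Theta$.
So in these ranks the Klein map is not proper, and
Theorem~\ref{main} cannot be strengthened to say that it is finite.

\end{document}
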